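\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mo}{\mathfrak{o}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\sym}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Correlations of Gauss sums]{Correlations of Gauss sums and Kummer's problem for tuples}
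\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g(n)$ be the normalized Gauss sum of order $r\geq 3$ and modulus $n$ in a number field containing the $r$-th roots of unity. We prove the analogue of Chowla's conjecture for $g$, for any number of shifts, at almost all scales. In particular, the Kummer classes of the cubic Gauss sums to the moduli $n+h_1,\dots,n+h_k$ are jointly equidistributed at almost all scales. For the pair correlation of cubic Gauss sums we obtain a power saving at every scale. The proofs rest on an entropy inequality and on the cubic theta function.
\end{abstract}

\setcounter{tocdepth}{2}\maketitle\tableofcontents

\section{Introduction}

Let $r\geq 3$, and let $K$ be a number field containing the $r$-th roots of unity, with ring of integers $\mo$ and discriminant $D$. For $n\in\mo$ coprime to $rD$, the normalized Gauss sum of order $r$ is
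\[
g(n):=(\N n)^{-1/2}\sum_{a\bmod n}\sym{a}{n}\exp\bigl(2\pi i\Tr(a/n)\bigr),
\]
where $\sym{\cdot}{\cdot}$ is the $r$-th power residue symbol. We put $g(n):=0$ for all other $n$. The distribution of these numbers, one modulus at a time, is a problem going back to Kummer. Their equidistribution at prime moduli was proved by Heath-Brown and Patterson \cite{HP} for $r=3$, and by Patterson \cite{P2} in general; see \cite{DR,DDHL} for recent refinements. This paper is about the joint distribution at neighbouring moduli, that is, about the shifted sums
\begin{equation}\label{shift}
\sum_{n} g(n+h_1)^{j_1}\cdots g(n+h_k)^{j_k}
\end{equation}
with fixed distinct shifts $h_i$. Cancellation in \eqref{shift} is the analogue for Gauss sums of Chowla's conjecture on the M\"obius function. Conjectures of this kind for complete exponential sums with varying modulus were put forward, in the case of Kloosterman sums, by El Abdalaoui, Shparlinski and Steiner \cite{ESS}. We establish cancellation in \eqref{shift} at almost all scales, for every $r$ and every $k$, with no average over the shifts.

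To state the result, we write $\av_{n\in A}$ for the average over $n\in\mo\cap A$, where $A\subseteq K_\infty:=K\otimes\RR$ is bounded. An empty average is $0$. We use the convention $0^j:=0$ for all $j\in\ZZ$, and we call $m:\mo\to\CC$ multiplicative if $m(ab)=m(a)m(b)$ for coprime $a,b$.

\begin{theorem}\label{thm1}
Let $h_1,\dots,h_k\in\mo$ be distinct, and let $j_1,\dots,j_k$ be integers with $r\nmid 2j_i$ for at least one $i$. Let $m_1,\dots,m_k$ be multiplicative functions with $|m_i|\leq 1$, and let $B\subseteq K_\infty$ be a bounded Jordan measurable set of positive volume. Put
\[
M(Y):=\av_{n\in YB}\ \prod_{i=1}^k g(n+h_i)^{j_i}m_i(n+h_i).
\]
Then
\[
\lim_{U\to\infty}\ \sup_{T\geq 1}\ \frac{1}{\log U}\int_T^{TU}|M(Y)|^2\,\frac{dY}{Y}=0.
\]
In particular, $M(Y)\to 0$ as $Y\to\infty$ outside a set of logarithmic density zero.
\end{theorem}

\begin{remark}
For the M\"obius function, the logarithmic form of Chowla's conjecture was proved by Tao \cite{Ta} for two shifts and by Tao and Ter\"av\"ainen \cite{TT1} for an odd number of shifts. Versions at almost all scales are in \cite{TT2}. Those results do not apply to $g$, which is not multiplicative. Theorem~\ref{thm1} has no restriction on $k$, and it needs no non-pretentiousness assumption on the $m_i$. We know of no earlier result on \eqref{shift} with $k\geq 2$ fixed shifts.
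\end{remark}

\begin{remark}
Some condition on the $j_i$ is necessary. If $r$ divides every $j_i$, then each $g^{j_i}$ is multiplicative and can be cancelled by $m_i$. For $r=3$, $K=\QQ(\sqrt{-3})$ and $m_i=1$, the excluded cases contain Chowla's conjecture for the M\"obius function of $K$, by \eqref{cube} below.
\end{remark}

The proof adapts Tao's entropy decrement argument \cite{Ta}. We use its conditional form from \cite{TT1}, and we pass to a stationary process as in \cite{FH}. The new point is that the failure of multiplicativity works in our favour. Multiplying all the moduli in \eqref{shift} by a prime $\varpi$ changes the summand by a character value that oscillates with $n$ modulo $\varpi$, and an entropy inequality shows that no bounded sequence can follow these oscillations for many primes at once. For a single modulus, the same twist underlies the bilinear estimates of \cite{HP}.

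For the rest of the introduction let $r=3$ and $K=\QQ(\sqrt{-3})$. If $\varpi\equiv 1\pmod 3$ has prime norm $p$, then $\sum_{x\bmod p}\exp(2\pi ix^3/p)=2\sqrt p\,\Re g(\varpi)$. Kummer divided the primes into three classes, according to whether $\Re g(\varpi)$ lies above $1/2$, between $-1/2$ and $1/2$, or below $-1/2$. We define the class of any squarefree $n$ coprime to $3$ in the same way. To be definite at the endpoints, write $\arg g(n)\in[s\pi/3,(s+1)\pi/3)$ with $0\leq s\leq 5$; the three classes are $s\in\{0,5\}$, $s\in\{1,4\}$ and $s\in\{2,3\}$.

\begin{cor}\label{cor1}
There is a set $\mathcal E\subseteq[1,\infty)$ of logarithmic density zero with the following property. Let $h_1,\dots,h_k\in\mo$ be distinct, and let $\mathcal S(Y)$ be the set of $n$ with $|n|\leq Y$ such that all $n+h_i$ are squarefree and coprime to $3$. Prescribe a Kummer class for each $i$. Then the number of $n\in\mathcal S(Y)$ for which every $n+h_i$ lies in its prescribed class is
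\[
3^{-k}\,\#\mathcal S(Y)+o(Y^2)\qquad\text{as } Y\to\infty,\ Y\notin\mathcal E.
\]
\end{cor}

A second application is a central limit theorem for short sums. Let $N_H$ be the number of $h\in\mo$ with $|h|\leq H$, and let $\rho:=3/(4\zeta_K(2))$ be the density of the squarefree elements coprime to $3$.

\begin{cor}\label{cor2}
For every bounded continuous function $\phi$ on $\CC$,
\[
\lim_{H\to\infty}\ \limsup_{\substack{Y\to\infty\\ Y\notin\mathcal E}}\ \Biggl|\av_{|n|\leq Y}\phi\Biggl(\frac{1}{\sqrt{\rho N_H}}\sum_{|h|\leq H}g(n+h)\Biggr)-\frac1\pi\int_\CC\phi(z)\exp(-|z|^2)\,dz\Biggr|=0.
\]
\end{cor}

For two cubic Gauss sums, automorphic methods remove the exceptional scales and save a power of the trivial bound $Y^2$. Let $\theta:=7/64$.

\begin{theorem}\label{thm2}
Let $0\neq h\in 3\mo$ and $W\in C_c^\infty(\CC^\times)$. For all $Y\geq 1$ and $\eps>0$,
\[
\sum_{n\equiv 1\,(\mathrm{mod}\,3)}g(n)\overline{g(n+h)}\,W(n/Y)\ll_{h,W,\eps}Y^{5/3+\theta+\eps}.
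\]
\end{theorem}

Here we use a device of Blomer and Harcos \cite{BH1,BH2}. One chooses automorphic vectors with prescribed Whittaker functions and estimates the product of their translates by Sobolev norms, which keeps the dependence on the level explicit.

\begin{remark}
Outside the case of Theorem~\ref{thm2}, we do not prove cancellation in \eqref{shift} at \emph{all} scales. That stronger form of the conjecture is left open.
\end{remark}

The inequality behind Theorem~\ref{thm1} holds for arbitrary bounded functions on any number field. It is stated as Theorem~\ref{thm3} in Section~\ref{bessel}. Section~\ref{part1} collects the facts that we quote and their immediate consequences.

\section{Part I: Background on Gauss sums and entropy}\label{part1}

\subsection{Notation}

Let $d:=[K:\QQ]$. We identify $\mo$ with $\ZZ^d$ by a fixed basis, and we write $\|\cdot\|$ for the resulting maximum norm. For $n\neq 0$ we put $\N n:=\#(\mo/n\mo)$ and $\langle n\rangle:=(\N n)^{1/d}$, so that $\|n\|\gg\langle n\rangle$. For $0<\delta\leq 1/2$ let $\mathcal C_\delta$ be the set of nonzero $n\in\mo$ such that
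\[
|n^\sigma/\langle n\rangle-1|\leq\delta\quad\text{for every embedding }\sigma:K\to\CC.
\]
On this cone $\|n\|\asymp\langle n\rangle$. Roots of unity in $K$ are regarded as complex numbers by a fixed embedding. All implied constants may depend on $K$, $r$, $k$ and the shifts.

\subsection{Twisted multiplicativity}

For $n$ coprime to $rD$ we have $|g(n)|=1$ if the ideal $n\mo$ is squarefree, and $g(n)=0$ otherwise. The Chinese remainder theorem gives
\begin{equation}\label{crt}
g(ab)=g(a)g(b)\sym{a}{b}\sym{b}{a}
\end{equation}
whenever $a,b$ are coprime to each other and to $rD$.

\begin{lemma}\label{twist}
Let $\varpi\equiv 1\pmod{r^3D}$ be a prime element. Then for all $n\in\mo$,
\[
g(\varpi n)=g(\varpi)g(n)\sym{n}{\varpi}^2.
\]
\end{lemma}

\begin{proof}
Both sides vanish unless $n$ is coprime to $\varpi rD$. The field $K$ has no real places, and by Hensel's lemma $\varpi$ is an $r$-th power at every place dividing $r$. Hence the reciprocity law \cite[Ch.~VI, \S8]{Ne} gives $\sym{\varpi}{n}=\sym{n}{\varpi}$, and we apply \eqref{crt}.
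\end{proof}

For such a prime, and for $h_i$, $j_i$ as in Theorem~\ref{thm1}, put
\[
\xi_\varpi(n):=\prod_{i=1}^k\sym{n+h_i}{\varpi}^{2j_i}.
\]
This function on $\mo/\varpi\mo$ vanishes on at most $k$ classes and has modulus $1$ elsewhere. The character $\sym{\cdot}{\varpi}$ has exact order $r$, and one of the exponents is not divisible by $r$. The $h_i$ are distinct modulo all but finitely many primes. Therefore Weil's bound for multiplicative character sums \cite[Theorem~11.23]{IK} gives
\begin{equation}\label{weil}
\alpha_\varpi:=\frac{1}{\N\varpi}\sum_{n\bmod\varpi}\xi_\varpi(n)\ll(\N\varpi)^{-1/2}.
\end{equation}

By Hecke's equidistribution theorem \cite[Ch.~XV, \S5]{La}, the prime ideals with a generator $\varpi\in\mathcal C_\delta$ satisfying $\varpi\equiv 1\pmod{r^3D}$ have positive density. Choosing one such generator for each of them, we obtain a set $\PP_\delta$ with
\begin{equation}\label{hecke}
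\sum_{\varpi\in\PP_\delta}\frac1{\N\varpi}=\infty.
\end{equation}

\subsection{Entropy}

For random variables with finitely many values, $\HH$ denotes entropy and $\II$ mutual information, with natural logarithms. We use subadditivity, the chain rule, and two further standard facts; see \cite{CT}. First, if $y$ is independent of $y'$, then
\begin{equation}\label{indep}
\II(X;y\mid y')=\II(X,y';y)\geq\II(X;y).
\end{equation}
Second, by Pinsker's inequality, the joint law of $(X,y)$ is within $\sqrt{2\II(X;y)}$ of the product of its marginals in the $\ell^1$-norm. So if a function $Z$ satisfies $\EE\,Z(X_0,y)=0$ for every fixed value $X_0$, then
\begin{equation}\label{pinsker}
|\EE\,Z(X,y)|^2\leq 2\|Z\|_\infty^2\,\II(X;y).
\end{equation}

\subsection{The cubic theta function}\label{thetasec}

In this subsection $r=3$, $K=\QQ(\sqrt{-3})$ and $\lambda:=\sqrt{-3}$. An element is called primary if it is $1$ modulo $3$. We have (see \cite{HP})
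\begin{equation}\label{cube}
g(n)^3=\mu(n)\,n/|n|\qquad\text{for primary }n.
\end{equation}
Multiplying $n$ by a unit does not change $g(n)^3$.

For primary $n$ put $t(n):=g(c)|q|$ if $n=cq^3$ with $c,q$ primary and $c$ squarefree, and put $t(n):=0$ if $n$ is not of this form. M\"obius inversion over primary $q$ gives
\begin{equation}\label{inversion}
g(n)=\sum_{q^3\mid n}\mu(q)\,|q|\,t(n/q^3).
\end{equation}

Let $G:=\PGL_2(\CC)=\PSL_2(\CC)$ with a fixed Haar measure, let $e(z):=\exp(2\pi i(z+\bar z))$, and write
\[
u(z):=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad u^-(z):=\begin{pmatrix}1&0\\z&1\end{pmatrix},\qquad a(y):=\begin{pmatrix}y&0\\0&1\end{pmatrix}.
\]
We identify the congruence subgroups $\Gamma(N)$ and $\Gamma_0(N)$ of $\SL_2(\mo)$ with their images in $G$. The Kubota character of $\Gamma(3)$ is given by $\kappa(\gamma):=\sym{\gamma_{21}}{\gamma_{11}}$ if $\gamma_{21}\neq0$, and by $\kappa(\gamma):=1$ otherwise.

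Patterson \cite{P1} determined the cubic theta function $\vartheta$; see also \cite[Section~5]{DR}. It is a square-integrable Laplace eigenfunction on hyperbolic $3$-space with eigenvalue $8/9$. As a function on $G$ it satisfies $\vartheta(\gamma x)=\kappa(\gamma)\vartheta(x)$ for $\gamma\in\Gamma(3)$, and
\begin{equation}\label{patterson}
\vartheta(u(z)a(y))=\sigma_0|y|^{2/3}+\sum_{0\neq\nu\in\lambda^{-3}\mo}\tau(\nu)\,|y|K_{1/3}(4\pi|\nu y|)\,e(\nu z),
\end{equation}
where $\sigma_0$ is a constant and $\tau(n)=27\,\overline{t(n)}$ for primary $n$.

Growth is measured by the height
\[
\hgt(x):=\max_{0\neq(c_1,c_2)\in\mo^2}\frac{|\det x|}{\|(c_1,c_2)x\|_2^2}.
\]
This is a function on $\PSL_2(\mo)\backslash G$, bounded away from zero, and the set $\{\hgt>T\}$ has volume $O(T^{-2})$. Directly from the definition,
\begin{equation}\label{height}
\hgt(u(z)a(y))\leq\max(|y|,|y|^{-1}).
\end{equation}
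The letter $\mathcal D$ denotes a left-invariant differential operator on $G$.

\begin{lemma}\label{vector}
For every $V\in C_c^\infty(\CC^\times)$ there is a smooth function $\Theta_V$ on $G$ such that
\begin{equation}\label{expansion}
\Theta_V(u(z)a(y))=\sum_{n\equiv1\,(\mathrm{mod}\,3)}\frac{\overline{t(n)}}{|n|}V(ny)\,e(nz)
\end{equation}
and $\mathcal D\Theta_V\ll_{V,\mathcal D}\hgt^{2/3}$ for every $\mathcal D$. If $\ell$ is the cube of a primary element, then $x\mapsto\Theta_V(a(\ell)x)$ transforms by $\kappa$ under $\Gamma(81)\cap\Gamma_0(\ell)$.
\end{lemma}

\begin{proof}
Let $\Theta(x)$ be the average of $\frac1{27}e(-b)\vartheta(u(b)x)$ over $b\in\lambda^{-3}\mo/3\mo$. This retains exactly the primary frequencies in \eqref{patterson}.

For $\gamma\in\Gamma(81)$, the matrix $u(b)\gamma u(-b)$ lies in $\Gamma(3)$, and its first column has entries $\gamma_{11}+b\gamma_{21}$ and $\gamma_{21}$. If $\gamma_{21}\neq0$, let $c$ be its part coprime to $\lambda$. By cubic reciprocity and its supplements, the symbol $\sym{\gamma_{21}}{\cdot}$ on primary elements has period $9c$, and $9c$ divides $b\gamma_{21}$. Thus $\Theta$ transforms by $\kappa$ under $\Gamma(81)$. Conjugation by $a(\ell)$ maps $\Gamma(81)\cap\Gamma_0(\ell)$ into $\Gamma(81)$. It divides $\gamma_{21}$ by a cube, so it also preserves $\kappa$.

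Since $K_{1/3}$ is positive, there is a Schwartz function $\varphi$ on $\CC$ with
\[
\int_\CC\varphi(z)e(yz)\,dz=\frac{V(y)}{|y|K_{1/3}(4\pi|y|)},
\]
the right hand side being $0$ near $y=0$. Put $\Theta_V(x):=\int_\CC\Theta(xu(z))\varphi(z)\,dz$. Then \eqref{expansion} and the transformation law follow.

At each cusp the constant term of $\vartheta$ is a multiple of $|y|^{2/3}$, since the other solution $|y|^{4/3}$ is not square-integrable. Hence $\vartheta\ll\hgt^{2/3}$. The same bound holds for its derivatives, because $\vartheta$ is reproduced by a smooth compactly supported kernel. Now $\hgt(u(b)xu(z))\ll\hgt(x)(1+|z|)^2$, and conjugating $\mathcal D$ by $u(z)$ gives an operator with coefficients polynomial in $z$ and $\bar z$. The growth bound follows from the rapid decay of $\varphi$.
\end{proof}

Finally, let $\Gamma$ be any congruence subgroup of $\PSL_2(\mo)$. By Blomer and Brumley \cite{BB}, the nonzero Laplace spectrum of $\Gamma$ lies in $[1-(2\theta)^2,\infty)$. The standard estimate for matrix coefficients (see \cite[Section~2]{Sh} and \cite[Section~5]{KO}) then gives the following. If $\Phi,\Psi\in C_c^\infty(\Gamma\backslash G)$, if $\Psi$ has integral zero, and if $0<v\leq1$, then
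\begin{equation}\label{mixing}
\int_{\Gamma\backslash G}\Phi(xa(v))\Psi(x)\,dx\ll_\eps v^{1-2\theta-\eps}\,\|\Phi\|_S\|\Psi\|_S.
\end{equation}
Here $\|\Phi\|_S$ is the sum of the norms $\|\mathcal D\Phi\|_{L^2(\Gamma\backslash G)}$ over a fixed finite set of operators $\mathcal D$. The measure is not normalized by the covolume, and the implied constant does not depend on $\Gamma$.

\section{Part II: Cancellation in shifted sums}

\subsection{Informal explanation of the argument}

This subsection is motivation only, and nothing in it is used later. Suppose that $g(n+h_1)\cdots g(n+h_k)$ has mean $\eta\neq0$ at all large scales. Pick a large random $x$ and look at the values of $g$ in a box around $x$ with $P$ points. If $\varpi$ is a prime of norm about $P$, then the box contains $O(1)$ configurations $\varpi(n+h_1),\dots,\varpi(n+h_k)$. By Lemma~\ref{twist}, the product of $g$ over such a configuration correlates with $\xi_\varpi(n)$. As $\xi_\varpi$ has mean nearly zero, the values of $g$ in the box carry about $|\eta|^2$ bits of information on $x$ modulo $\varpi^2$.

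There are about $P/\log P$ such primes, and the corresponding residues of $x$ are independent. So these primes account for $|\eta|^2/\log P$ bits per lattice point. The contributions of different dyadic values of $P$ add up, and their sum diverges. But a bounded sequence, read to fixed precision, holds only $O(1)$ bits per lattice point.

For a multiplicative function there is no factor $\xi_\varpi$. The corresponding argument then leaves an average of correlations over the dilated shifts $\varpi h_i$, and that average is the source of the restrictions on $k$ in \cite{Ta,TT1}. Here it is multiplied by $\alpha_\varpi$ and disappears.

\subsection{A Bessel inequality for dilated correlations}\label{bessel}

The following result holds for any number field $K$.

\begin{theorem}\label{thm3}
Let $h_1,\dots,h_k\in\mo$, and let $F_1,\dots,F_k:\mo\to\CC$ be arbitrary functions with $|F_i|\leq1$. Let $B$ be as in Theorem~\ref{thm1}. Let $\PP\subseteq\mathcal C_{1/2}$ be a finite set of prime elements generating distinct ideals. For each $\varpi\in\PP$ let $w_\varpi$ be a function on $\mo/\varpi\mo$ with $|w_\varpi|\leq1$ and mean zero. Then
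\[
\limsup_{Y\to\infty}\ \sum_{\varpi\in\PP}\frac1{\N\varpi}\Biggl|\av_{n\in\varpi^{-1}YB}w_\varpi(n)\prod_{i=1}^kF_i(\varpi(n+h_i))\Biggr|^2\leq C,
\]
where $C$ depends only on $K$, $k$ and $h_1,\dots,h_k$.
\end{theorem}

\begin{proof}
Denote the inner average by $A_\varpi(Y)$. Choose a sequence $Y\to\infty$ along which the upper limit is attained and each $A_\varpi(Y)$ tends to a limit $A_\varpi$.

We first construct a stationary process. Let $x$ be uniformly distributed in $\mo\cap YB$, and put $y_\varpi:=x\bmod\varpi^2$ for $\varpi\in\PP$. The unit disc lies in the convex hull of the four point set $\mathcal A:=\{\pm1\pm\sqrt{-1}\}$. We may therefore choose random variables $X_i(b)\in\mathcal A$, for $1\leq i\leq k$ and $b\in\mo$, which are independent conditionally on $x$ and satisfy
\[
\EE(X_i(b)\mid x)=F_i(x+b).
\]
We take the conditional law of $X_i(b)$ to be a fixed function of $F_i(x+b)$.

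The pair $(X,y)$ takes values in the compact space $(\mathcal A^k)^{\mo}\times\prod_{\varpi\in\PP}\mo/\varpi^2\mo$. Along a subsequence its law converges weakly, and from now on $(X,y)$ has the limit law. A fixed translation changes $\mo\cap YB$ by $o(Y^d)$ elements, so this law is invariant under
\begin{equation}\label{stationary}
(X,y)\mapsto(X(\cdot+b),y+b),\qquad b\in\mo.
\end{equation}
In particular $y$ is uniformly distributed, and the $y_\varpi$ are independent. By the construction of the $X_i(b)$, we also have
\begin{equation}\label{mean}
\EE\Biggl(\mathbf 1_{\varpi\mid y_\varpi}\,w_\varpi(y_\varpi/\varpi)\prod_{i=1}^kX_i(\varpi h_i)\Biggr)=\frac{A_\varpi}{\N\varpi}.
\end{equation}

Next we bound the total information that $X$ carries about $y$. For an integer $s\geq0$ let $Q_s:=\{0,\dots,2^s-1\}^d\subseteq\mo$, and let $X^{(s)}$ be the restriction of $X$ to $Q_s$. For $\varpi\in\PP$ let $s(\varpi)$ be the least $s$ with
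\[
2^s\geq\langle\varpi\rangle+4\max_i\|\varpi h_i\|.
\]
Since $\varpi\in\mathcal C_{1/2}$, we have
\begin{equation}\label{size}
\N\varpi\leq2^{ds(\varpi)}\ll\N\varpi.
\end{equation}
Let $y^{(s)}$ be the tuple of those $y_\varpi$ with $s(\varpi)<s$, and put
\[
E_s:=2^{-ds}\,\HH(X^{(s)}\mid y^{(s)}).
\]
Then $E_s\geq0$ and $E_0\leq k\log4$.

The cube $Q_{s+1}$ is a union of $2^d$ translates of $Q_s$, and each map \eqref{stationary} merely permutes the possible values of $y^{(s+1)}$. Subadditivity and stationarity therefore give
\[
\HH(X^{(s+1)}\mid y^{(s+1)})\leq2^d\,\HH(X^{(s)}\mid y^{(s+1)}).
\]
We pass from $y^{(s)}$ to $y^{(s+1)}$ by adjoining the $y_\varpi$ with $s(\varpi)=s$ one at a time. Each is independent of the variables before it, so the chain rule and \eqref{indep} give
\[
\HH(X^{(s)}\mid y^{(s+1)})\leq\HH(X^{(s)}\mid y^{(s)})-\sum_{s(\varpi)=s}\II(X^{(s)};y_\varpi).
\]
The last two displays show that $E_{s+1}\leq E_s-2^{-ds}\sum_{s(\varpi)=s}\II(X^{(s)};y_\varpi)$. Summing over $s$, we obtain
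\begin{equation}\label{budget}
\sum_{\varpi\in\PP}2^{-ds(\varpi)}\,\II(X^{(s(\varpi))};y_\varpi)\leq k\log4.
\end{equation}

It remains to bound each term of \eqref{budget} from below. Fix $\varpi\in\PP$ and write $s=s(\varpi)$. Let $Q'$ be the set of $b\in Q_s$ such that $b+\varpi h_i\in Q_s$ for all $i$. By the choice of $s$ we have $\#Q'\geq2^{d(s-1)}\geq2^{-d}\N\varpi$. Consider
\[
Z(X^{(s)},y_\varpi):=\sum_{\substack{b\in Q'\\ \varpi\mid y_\varpi+b}}w_\varpi\Bigl(\frac{y_\varpi+b}{\varpi}\Bigr)\prod_{i=1}^kX_i(b+\varpi h_i).
\]
Two distinct elements $b$ in this sum differ by a multiple of $\varpi$, so their distance is $\gg\langle\varpi\rangle\gg2^s$. Thus the sum has $O(1)$ terms, and $\|Z\|_\infty\ll1$. For each fixed value of $X^{(s)}$, the average of $Z$ over $y_\varpi$ is zero, because $w_\varpi$ has mean zero. On the other hand, stationarity and \eqref{mean} give
\[
\EE\,Z(X^{(s)},y_\varpi)=\frac{\#Q'}{\N\varpi}\,A_\varpi.
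\]
Hence \eqref{pinsker} yields $|A_\varpi|^2\ll\II(X^{(s)};y_\varpi)$. Inserting this in \eqref{budget} and using \eqref{size}, we get $\sum_{\varpi\in\PP}|A_\varpi|^2/\N\varpi\ll1$, as required.
\end{proof}

\subsection{Correlations of arbitrary order}

We now prove Theorem~\ref{thm1}. Put $F_i:=g^{j_i}m_i$ and $f(n):=\prod_iF_i(n+h_i)$. For $\varpi\in\PP_\delta$ put $c_\varpi:=\prod_iF_i(\varpi)$, so that $|c_\varpi|=\prod_i|m_i(\varpi)|$. Lemma~\ref{twist} gives
\begin{equation}\label{covariance}
\prod_{i=1}^kF_i(\varpi(n+h_i))=c_\varpi\,\xi_\varpi(n)f(n)\qquad\text{for all }n\in\mo.
\end{equation}
If $\varpi$ divides some $n+h_i$, then both sides are zero by our convention on $0^j$.

Suppose first that $\sum_{\varpi\in\PP_\delta}|c_\varpi|^2/\N\varpi$ converges for some $\delta$. By \eqref{hecke} and the inequality $1-|c_\varpi|^2\leq2\sum_i(1-|m_i(\varpi)|)$, there is an index $i$ with
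\[
\sum_{\varpi\in\PP_\delta}\frac{1-|m_i(\varpi)|}{\N\varpi}=\infty.
\]
Let $\PP\subseteq\PP_\delta$ be finite. Since $F_i$ is supported on squarefree elements, $|F_i(n)|$ is at most the product of the $|m_i(\varpi)|$ over those $\varpi\in\PP$ that divide $n$. This majorant is periodic, and therefore
\[
\limsup_{Y\to\infty}|M(Y)|\leq\prod_{\varpi\in\PP}\Bigl(1-\frac{1-|m_i(\varpi)|}{\N\varpi}\Bigr).
\]
The product can be made arbitrarily small. Thus $M(Y)\to0$, and the theorem holds in this case.

Now suppose that the series diverges for every $\delta$, and let $0<\eps<1$. As $B$ is Jordan measurable, the symmetric difference of $B$ and $zB$ has volume tending to $0$ when $z\to1$ in $K_\infty$. So we can fix $\delta$ such that every $\varpi\in\PP_\delta$ satisfies
\begin{equation}\label{shape}
\limsup_{Y\to\infty}\Bigl|\av_{n\in\varpi^{-1}YB}f(n)-M(Y/\langle\varpi\rangle)\Bigr|\leq\eps.
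\end{equation}
Next we fix a finite set $\PP\subseteq\PP_\delta$ with
\[
L:=\sum_{\varpi\in\PP}\frac{|c_\varpi|^2}{\N\varpi}\geq\eps^{-2}.
\]
We apply Theorem~\ref{thm3} with $w_\varpi:=(\overline{\xi_\varpi}-\overline{\alpha_\varpi})/2$. By \eqref{covariance} and \eqref{weil}, and because $|\xi_\varpi|=1$ outside $k$ residue classes, the inner average there equals
\[
\frac{c_\varpi}{2}\av_{n\in\varpi^{-1}YB}f(n)+O\bigl((\N\varpi)^{-1/2}\bigr)
\]
for all large $Y$. The sum of $(\N\varpi)^{-2}$ is bounded. Together with \eqref{shape}, this shows that
\begin{equation}\label{convex}
\frac1L\sum_{\varpi\in\PP}\frac{|c_\varpi|^2}{\N\varpi}\,\bigl|M(Y/\langle\varpi\rangle)\bigr|^2\ll\frac1L+\eps^2\ll\eps^2
\end{equation}
for all $Y\geq Y_0$, where $Y_0$ may depend on all the choices made.

We integrate the left hand side of \eqref{convex} against $dY/Y$ over $[T,TU]$. The range $1\leq Y<Y_0$ contributes at most $\log Y_0$. Replacing $Y/\langle\varpi\rangle$ by $Y$ changes the integral of $|M|^2$ by at most $2\log\langle\varpi\rangle$. The weights in \eqref{convex} sum to $1$, so
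\[
\limsup_{U\to\infty}\ \sup_{T\geq1}\ \frac1{\log U}\int_T^{TU}|M(Y)|^2\,\frac{dY}Y\ll\eps^2.
\]
This proves the first assertion. For the second, each set $\{Y:|M(Y)|>1/l\}$ with $l\geq1$ has logarithmic density zero. The union of sufficiently distant tails of these sets again has logarithmic density zero, and $M(Y)\to0$ outside it. The proof of Theorem~\ref{thm1} is complete.

\subsection{Kummer's classes and short sums}

We turn to Corollaries~\ref{cor1} and \ref{cor2}. Let $r=3$, $K=\QQ(\sqrt{-3})$, $m_i=1$, and let $B$ be the unit disc. There are only countably many choices of $k$, $(h_i)$ and $(j_i)$. By the diagonal argument just used, a single exceptional set $\mathcal E$ serves for all of them.

For a function $R$ on $(S^1\cup\{0\})^k$, let $R^\natural$ be its average under multiplication of the coordinates by independent cube roots of unity. We claim that for continuous $R$,
\begin{equation}\label{symmetry}
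\av_{|n|\leq Y}(R-R^\natural)\bigl(g(n+h_1),\dots,g(n+h_k)\bigr)\to0\qquad\text{as }Y\to\infty,\ Y\notin\mathcal E.
\end{equation}
Indeed, by the Stone--Weierstrass theorem it suffices to consider $R=\prod_{i\in I}z_i^{j_i}$ with $I\subseteq\{1,\dots,k\}$. If $3\mid j_i$ for all $i\in I$, then $R=R^\natural$. Otherwise $R^\natural=0$, and Theorem~\ref{thm1} applies.

For Corollary~\ref{cor1}, let $R$ be the indicator function of the product of the prescribed classes, extended by zero off $(S^1)^k$. Each orbit of the cube roots of unity on $S^1$ meets each class exactly once, so $R^\natural=3^{-k}$ on $(S^1)^k$. Let $R_\delta$ be the average of $R$ over rotations of the coordinates by angles in $[-\delta,\delta]$. Then $R_\delta$ is continuous and $R_\delta^\natural=R^\natural$.

The values of $R$ and $R_\delta$ at $(g(n+h_i))_i$ differ only if some $g(n+h_i)$ is within an angle $\delta$ of a sixth root of unity. By \eqref{cube}, the argument of $n+h_i$ is then within $3\delta$ of a multiple of $\pi/3$. This happens for a proportion $O(\delta)+o(1)$ of all $|n|\leq Y$. We apply \eqref{symmetry} to $R_\delta$ and let $\delta\to0$, which gives Corollary~\ref{cor1}.

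For Corollary~\ref{cor2}, apply \eqref{symmetry} with the shifts $|h|\leq H$. It allows us to replace the summand by
\begin{equation}\label{random}
\EE\,\phi\Biggl(\frac1{\sqrt{\rho N_H}}\sum_{|h|\leq H}\zeta_h\,g(n+h)\Biggr),
\end{equation}
where the $\zeta_h$ are independent uniform cube roots of unity. The nonzero terms of the inner sum are independent and have modulus $1$ and mean zero, and their squares also have mean zero. Their number is $\sum_{|h|\leq H}|g(n+h)|^2$.

Truncating the squarefree sieve shows that $|g|^2$ is a limit in mean of periodic functions whose means tend to $\rho$. So, as $H\to\infty$, the number of nonzero terms is $(\rho+o(1))N_H$ outside a set of $n$ of upper density $o(1)$. For the remaining $n$, Lyapunov's central limit theorem shows that \eqref{random} tends uniformly to the Gaussian integral of $\phi$. This proves Corollary~\ref{cor2}.

\subsection{A power saving for pairs of cubic Gauss sums}

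Finally we prove Theorem~\ref{thm2}, in the notation of Section~\ref{thetasec}. Implied constants may now depend on $h$, $W$ and $\eps$, and the value of $\eps$ may change from line to line. We may assume that $Y$ is large, and we put $v:=1/Y$. By \eqref{inversion}, the sum in the theorem equals
\begin{equation}\label{opened}
\sum_{q_1,q_2}\mu(q_1)\mu(q_2)\,|q_1q_2|\,S(q_1^3,q_2^3),
\end{equation}
where all variables are primary and
\[
S(\ell_1,\ell_2):=\sum_{\ell_2n_2-\ell_1n_1=h}t(n_1)\overline{t(n_2)}\,W(\ell_1n_1v).
\]

\begin{lemma}\label{pair}
Uniformly for cubes $\ell_1,\ell_2$ of primary elements, $S(\ell_1,\ell_2)\ll Y^{4/3+2\theta+\eps}$.
\end{lemma}

\begin{proof}
The sum is empty unless $|\ell_1|,|\ell_2|\ll Y$. By the theorem of Dixmier and Malliavin \cite{DM}, $W$ is a finite sum of convolutions of two functions in $C_c^\infty(\CC^\times)$. We may thus assume that
\[
W(y)=\int_{\CC^\times}W_0(ys)\,\omega(s)\,d^\times s,\qquad W_0,\omega\in C_c^\infty(\CC^\times).
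\]
Put $V_1(y):=|y|\overline{W_0(y)}$, and choose $V_2\in C_c^\infty(\CC^\times)$ equal to $|y|$ on a neighbourhood of the support of $W_0$.

Let $\chi$ be a smooth function on $\PSL_2(\mo)\backslash G$ with values in $[0,1]$, which equals $1$ for $\hgt\leq C_1Y$, vanishes for $\hgt\geq C_2Y$, and has derivatives bounded independently of $Y$. One obtains it by convolving the indicator function of a set $\{\hgt\leq CY\}$ with a fixed bump function. By \eqref{height} we can choose the constant $C_1$ so that $\chi(a(\ell_i)u(z)a(sv))=1$ for all $z\in\CC$ and all $s$ in the support of $\omega$. Define
\[
\Phi(x):=\overline{(\chi\Theta_{V_1})(a(\ell_1)x)}\cdot(\chi\Theta_{V_2})(a(\ell_2)x).
\]
By Lemma~\ref{vector} the Kubota characters cancel. So $\Phi$ is invariant under $\Gamma:=\Gamma(81)\cap\Gamma_0(\ell_1\ell_2)$, which has index $J\ll|\ell_1\ell_2|^2Y^\eps$ in $\PSL_2(\mo)$.

We bound the derivatives of $\Phi$ by the Leibniz rule and Lemma~\ref{vector}. Pointwise we get $\mathcal D\Phi\ll Y^{4/3}$. Each group $a(\ell_i)\Gamma a(\ell_i)^{-1}$ is again a subgroup of index $J$ in $\PSL_2(\mo)$. Hence Cauchy--Schwarz gives
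\[
\int_{\Gamma\backslash G}|\mathcal D\Phi|^2\ll J\int_{\PSL_2(\mo)\backslash G}\mathbf 1_{\hgt\leq C_2Y}\,\hgt^{8/3}\ll JY^{2/3},
\]
and therefore
\begin{equation}\label{sobolev}
\|\Phi\|_S\ll|\ell_1\ell_2|\,Y^{1/3+\eps}.
\end{equation}

Fix $\beta\in C_c^\infty(\CC)$ whose translates by $81\mo$ sum to the constant $\vol(\CC/81\mo)^{-1}$. For $\nu\in\mo$, the integral of $\beta(z)e(\nu z)$ is then $1$ if $\nu=0$, and $0$ otherwise. Multiplying out the two expansions \eqref{expansion}, we find for large $Y$ that
\begin{equation}\label{period}
\int_{\CC^\times}\int_\CC\Phi(u(z)a(sv))\,\beta(z)e(-hz)\,\frac{\omega(s)}{|s|^2}\,dz\,d^\times s=|\ell_1\ell_2|\,v^2\,S(\ell_1,\ell_2).
\end{equation}

To turn this into a matrix coefficient, fix an even function $\eta\in C_c^\infty(\CC)$ with integral $1$. We have $u^-(w)a(v)=a(v)u^-(wv)$, and the first moments of $\eta$ vanish. Taylor's formula and the pointwise bound for the second derivatives of $\Phi$ give
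\[
\int_\CC\Phi\bigl(u(z)a(s)u^-(w)a(v)\bigr)\,\eta(w)\,dw=\Phi(u(z)a(sv))+O(v^2Y^{4/3}).
\]
The map $(z,s,w)\mapsto u(z)a(s)u^-(w)$ is a diffeomorphism onto an open subset of $G$. It carries the measure $\beta(z)e(-hz)\omega(s)|s|^{-2}\eta(w)\,dz\,d^\times s\,dw$ to $\Psi_0(x)\,dx$, where $\Psi_0\in C_c^\infty(G)$ does not depend on $Y$, $\ell_1$ or $\ell_2$. As $h\neq0$, the integral of $\Psi_0$ is zero.

Put $\Psi(x):=\sum_{\gamma\in\Gamma}\Psi_0(\gamma x)$. Only $O(1)$ terms are nonzero at any point, because $\Gamma\subseteq\PSL_2(\mo)$. Thus $\|\Psi\|_S\ll1$, and $\Psi$ has integral zero. After unfolding, \eqref{period}, \eqref{mixing} and \eqref{sobolev} give
\[
|\ell_1\ell_2|\,v^2\,S(\ell_1,\ell_2)=\int_{\Gamma\backslash G}\Phi(xa(v))\Psi(x)\,dx+O(Y^{-2/3})\ll|\ell_1\ell_2|\,Y^{-2/3+2\theta+\eps}.
\]
This proves the lemma.
\end{proof}

Let $1\leq\Delta\leq Y^{1/3}$. By Lemma~\ref{pair}, the terms of \eqref{opened} with $|q_1q_2|\leq\Delta$ contribute $O(\Delta^3Y^{4/3+2\theta+\eps})$.

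We estimate the other terms trivially. Insert the definition of $t$, and merge $q_i^3$ with the cube part of $n_i$ to form a cube $b_i^3$. Each $b_i$ arises in $O(Y^\eps)$ ways, so these terms contribute
\[
\ll Y^\eps\sum_{|b_1b_2|>\Delta}|b_1b_2|\ \#\{n:\ |n|\asymp Y,\ b_1^3\mid n,\ b_2^3\mid n+h\}.
\]
The count vanishes unless $\gcd(b_1,b_2)^3$ divides $h$. If $|b_1b_2|\leq Y^{1/3}$, it is therefore $O(Y^2|b_1b_2|^{-6})$, and this range contributes $O(Y^{2+\eps}\Delta^{-3})$.

If $|b_1b_2|>Y^{1/3}$, we may assume by symmetry that $|b_1|\geq|b_2|$, so that $|b_1|>Y^{1/6}$. Given $b_1$, there are $O(Y^2|b_1|^{-6})$ choices of $n$, and then $O(Y^\eps)$ choices of $b_2$. The weight is at most $|b_1|^2$. This range therefore contributes
\[
\ll Y^{2+\eps}\sum_{|b_1|>Y^{1/6}}|b_1|^{-4}\ll Y^{5/3+\eps}.
\]

Altogether, \eqref{opened} is
\[
\ll Y^\eps\bigl(\Delta^3Y^{4/3+2\theta}+Y^2\Delta^{-3}+Y^{5/3}\bigr).
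\]
The choice $\Delta^3:=Y^{1/3-\theta}$ gives $O(Y^{5/3+\theta+\eps})$, which proves Theorem~\ref{thm2}.

\begin{thebibliography}{DDHL}

\bibitem[BB]{BB} V. Blomer, F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. \textbf{174} (2011).

\bibitem[BH1]{BH1} V. Blomer, G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. \textbf{144} (2008).

\bibitem[BH2]{BH2} V. Blomer, G. Harcos, \emph{Twisted $L$-functions over number fields and Hilbert's eleventh problem}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[CT]{CT} T. M. Cover, J. A. Thomas, \emph{Elements of information theory}, 2nd ed., Wiley, 2006.

\bibitem[DDHL]{DDHL} C. David, A. Dunn, A. Hamieh, H. Lin, \emph{Quartic Gauss sums over primes and metaplectic theta functions}, arXiv:2306.11875.

\bibitem[DM]{DM} J. Dixmier, P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. \textbf{102} (1978).

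\bibitem[DR]{DR} A. Dunn, M. Radziwi{\l}{\l}, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, Ann. of Math. \textbf{200} (2024).

\bibitem[ESS]{ESS} E. H. El Abdalaoui, I. E. Shparlinski, R. S. Steiner, \emph{Chowla and Sarnak conjectures for Kloosterman sums}, Math. Nachr. \textbf{297} (2024).

\bibitem[FH]{FH} N. Frantzikinakis, B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. \textbf{187} (2018).

\bibitem[HP]{HP} D. R. Heath-Brown, S. J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. Reine Angew. Math. \textbf{310} (1979).

\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[KO]{KO} A. Kontorovich, H. Oh, \emph{Apollonian circle packings and closed horospheres on hyperbolic $3$-manifolds}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[La]{La} S. Lang, \emph{Algebraic number theory}, 2nd ed., Springer, 1994.

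\bibitem[Ne]{Ne} J. Neukirch, \emph{Algebraic number theory}, Springer, 1999.

\bibitem[P1]{P1} S. J. Patterson, \emph{A cubic analogue of the theta series I, II}, J. Reine Angew. Math. \textbf{296} (1977).

\bibitem[P2]{P2} S. J. Patterson, \emph{The distribution of general Gauss sums and similar arithmetic functions at prime arguments}, Proc. London Math. Soc. \textbf{54} (1987).

\bibitem[Sh]{Sh} Y. Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. \textbf{152} (2000).

\bibitem[Ta]{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).

\bibitem[TT1]{TT1} T. Tao, J. Ter\"av\"ainen, \emph{Odd order cases of the logarithmically averaged Chowla conjecture}, J. Th\'eor. Nombres Bordeaux \textbf{30} (2018).

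\bibitem[TT2]{TT2} T. Tao, J. Ter\"av\"ainen, \emph{The structure of correlations of multiplicative functions at almost all scales, with applications to the Chowla and Elliott conjectures}, Algebra Number Theory \textbf{13} (2019).

\end{thebibliography}

\end{document}
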